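\documentclass[10pt,a4paper,twoside]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\newenvironment{proof}{\noindent{\it Proof\,:}}{\hfill$\Diamond$\medskip}

\title{The integers are diophantine in the field of complex meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
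We prove a local-global principle for the equation $x^3+gy^3=h$ in meromorphic functions on an open Riemann surface. It gives a diophantine definition of the relation $f(c)=0$ in the field of meromorphic functions on $\C$. We deduce that the first-order theory of this field is undecidable, and that Hilbert's Tenth Problem for it, with coefficients in $\Z[z,e^z]$, has a negative answer, even for systems of diagonal quadratic equations. More generally, in the field of meromorphic functions on any Stein manifold, the integers are diophantine with two parameters, and the ring of holomorphic functions is defined by a formula which has no parameters and does not depend on the manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

By the theorem of Davis, Putnam, J. Robinson and Matiyasevich \cite{Matiyasevich}, no algorithm decides which polynomial equations have a solution in the integers. The same question can be asked for solutions in analytic or meromorphic functions. One can also ask whether the whole first-order theory of such a ring is decidable.

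Over the $p$-adic numbers, Lipshitz and Pheidas \cite{LipshitzPheidas} proved the undecidability of the diophantine problem for entire functions. Vidaux \cite{Vidaux} did so for meromorphic functions, in a language with an extra predicate for `$f(0)=0$'. Pasten \cite{Pasten} solved B\"uchi's problem for these functions, and concluded that both results remain true when multiplication is replaced by the predicate `$f$ is a square'.

Over the complex numbers, B\"uchi's problem was solved by Vojta \cite{Vojta}, but the questions of decidability have been harder. R. Robinson \cite{Robinson} showed in 1951 that the first-order theory of the \emph{ring} of entire functions is undecidable. Becker, Henson and Rubel \cite{BHR} and Huuskonen \cite{Huuskonen} studied in depth the rings of holomorphic functions on plane domains. In these rings one can speak about the values of a function, because $f(c)=0$ means that $z-c$ divides $f$. In the \emph{field} of meromorphic functions, divisibility says nothing. This leads to the following problem.

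\begin{problem}\label{main}
Let $\Mcal$ be the field of meromorphic functions on $\C$. Is its first-order theory decidable? Can one define in $\Mcal$ the integers, the entire functions, or the relation $f(c)=0$?
\end{problem}

To our knowledge these questions have remained open; see the survey \cite{PZ} for the background. The closest results concern other structures: Pheidas and Vidaux \cite{PV} treat meromorphic functions of at least two variables, with a predicate for evaluation, and \cite{CGPPV} treats rings of exponential polynomials. On the algebraic side, Iss'sa \cite{Isssa} proved that the field of meromorphic functions on a Stein variety determines the ring of holomorphic functions. His characterization quantifies over valuations, so it is not of first order.

In this work we solve Problem \ref{main}, and we prove the corresponding undecidability and definability results for every Stein manifold. The starting point is the following fact.

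\medskip
\textit{A function $f\in\Mcal$ vanishes at the point $c\in\C$ if and only if the equation
$$
(z-c)x^3+(z-c)^2y^3=z-c+f^3
$$
has a solution $x,y\in\Mcal$.}
\medskip

Since J. Robinson \cite{JRobinson}, valuations are usually defined through the local-global principle for quadratic forms. This is of no use here, because a conic has points over every completion $\C((z-c))$. A curve of genus one can fail to have such points. We show that, for diagonal cubics over an open Riemann surface, this is the only obstruction to a global point. The proof is an instance of the Oka principle, close in spirit to Kodaira's theory of elliptic fibrations \cite{Kodaira}. The idea of testing orders of poles modulo a fixed integer was suggested by the pole-parity construction in the recent solution of Hilbert's Tenth Problem over $\Q$ \cite{OpenAI}. We use no result of that work.

Two neighbouring problems are \emph{not} settled here. Our diophantine definition of $\Z$ in $\Mcal$ uses one transcendental coefficient. With coefficients in $\Z[z]$ we obtain the undecidability of the $\exists\forall$-theory, but not that of the existential theory. Also, non-compactness is essential to the method, so we obtain nothing about the decidability of $\C(z)$ (see \cite{DF} for recent progress on that field).

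\section{Main results}

All manifolds are connected and of positive dimension. For a complex manifold $X$, we write $\Acal(X)$ for the ring of holomorphic functions and $\Mcal(X)$ for the field of meromorphic functions on $X$. We put $\Acal=\Acal(\C)$ and $\Mcal=\Mcal(\C)$, with variable $z$. Recall that the Stein manifolds of dimension one are the open (that is, non-compact) Riemann surfaces.

We use the languages $\Lcal_R=\{0,1,+,\cdot\}$ and $\Lcal_R^z=\Lcal_R\cup\{z\}$. Subtraction in a formula is an abbreviation.

\subsection{Representation of meromorphic functions by cubic forms}

\begin{theorem}\label{Cubic}
Let $X$ be an open Riemann surface and let $g,h\in\Mcal(X)$ be non-zero. The equation
$$
x^3+gy^3=h
$$
has a solution in $\Mcal(X)$ if and only if there is no point $p\in X$ at which the three integers $0$, $\ord_pg$, $\ord_ph$ are pairwise incongruent modulo $3$.
\end{theorem}

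For the special equation $x^3+y^3=z$, see \cite{GH}. We will apply the theorem through the positive existential $\Lcal_R$-formula
$$
Q[u,s]:\quad \exists x\,\exists y\ \left(ux^3+u^2y^3=u+s^3\right).
$$

\begin{corollary}\label{Qcrit}
Let $X$ be an open Riemann surface and let $u,s\in\Mcal(X)$ with $u\ne0$. Then $Q[u,s]$ holds in $\Mcal(X)$ if and only if $3\ord_ps>\ord_pu$ at every point $p$ such that $3\nmid\ord_pu$.
\end{corollary}

Here $\ord_p0=+\infty$. Both statements are proved in Section \ref{SecCubic}.

\subsection{A diophantine definition of the integers}

Consider the positive existential $\Lcal_R$-formula
$$
D[n,t,s]:\quad \exists w\ (w^2=n^5+1)\ \wedge\ Q[t-n,s].
$$

\begin{theorem}\label{Dioph}
Let $X$ be a Stein manifold. There exists a non-constant $t\in\Acal(X)$ such that
$$
\Z=\{n\in\Mcal(X)\colon D[n,t,\sin\pi t]\mbox{ holds in }\Mcal(X)\}.
$$
For $X=\C$ one can take $t=z$.
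\end{theorem}

The functions $t$ and $\sin\pi t$ are algebraically independent. Hence $\Z[t,\sin\pi t]$ is a polynomial ring, and its elements can be given to an algorithm.

\begin{corollary}\label{H10}
With $X$ and $t$ as in Theorem \ref{Dioph}, no algorithm decides whether a system of polynomial equations with coefficients in $\Z[t,\sin\pi t]$ has a solution in $\Mcal(X)$.
\end{corollary}

The proofs are in Section \ref{SecDioph}.

\subsection{First-order theories of fields of meromorphic functions}

\begin{theorem}\label{Def}
There are three $\Lcal_R$-formulas, without parameters, which define $\Z$, $\Acal(X)$ and $\C$ in $\Mcal(X)$ for every Stein manifold $X$.
\end{theorem}

In particular, every isomorphism between two such fields preserves the holomorphic functions. Thus Theorem \ref{Def} is a first-order form of the theorem of Iss'sa for manifolds. It also extends Huuskonen's theorem \cite{Huuskonen} on the definability of constants.

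\begin{corollary}\label{Undec}
Let $X$ and $X'$ be Stein manifolds.
\begin{enumerate}
\item The field $\Mcal(X)$ interprets second-order arithmetic without parameters. In particular, its $\Lcal_R$-theory is undecidable.
\item The fields $\Mcal(X)$ and $\Mcal(X')$ are elementarily equivalent if and only if the rings $\Acal(X)$ and $\Acal(X')$ are.
\end{enumerate}
\end{corollary}

These results are proved in Section \ref{SecFirst}. For the plane we can be more precise, as we show in Section \ref{SecPlane}.

\begin{theorem}\label{Plane}
The following hold in $\Mcal$.
\begin{enumerate}
\item The relation `$c\in\C$ and $f(c)=0$' is positive existential over $\Lcal_R^z$.
\item The ring $\Acal$ has a universal definition over $\Lcal_R^z$.
\item The $\exists\forall$-theory of $\Mcal$ over $\Lcal_R^z$ is undecidable.
\item The set $\Z$ is positive existential over $\Lcal_R^z\cup\{e^z\}$.
\end{enumerate}
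\end{theorem}

Items (2) and (3) are analogues of theorems of Koenigsmann for $\Q$ \cite{Koenigsmann}. By Item (1), the predicate `$f(0)=0$' used in \cite{Vidaux} and \cite{Pasten} is superfluous in the complex case.

We can also describe all the definable sets. Fix a computable enumeration $(q_k)_{k\in\N}$ of $\Q(i)$. The map $\kappa(f)=(f(q_k))_k$ is an injection of $\Mcal$ into the Polish space $\Pro^1(\C)^\N$. We call a subset of $\Mcal^m$ \emph{projective} if its image under $\kappa$ is projective in the sense of descriptive set theory.

\begin{theorem}\label{Proj}
A subset of $\Mcal^m$ is definable with parameters in the field $\Mcal$ if and only if it is projective.
\end{theorem}

For example, the derivative and the subfield $\C(z)$ are definable in $\Mcal$.

\subsection{Undecidability in B\"uchi's language}

As in \cite{Pasten}, let $\Lcal_2^z=\{0,1,+,P_2,f_z\}$, where $P_2$ stands for the set of squares and $f_z$ for the graph of multiplication by $z$. In Section \ref{SecBuchi} we combine the results above with Vojta's theorem.

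\begin{theorem}\label{Buchi}
The $\Lcal_2^z$-theory of $\Mcal$ is undecidable. Moreover, no algorithm decides whether a finite system
$$
\sum_j a_{ij}x_j^2=b_i,\qquad a_{ij},b_i\in\Z[z,e^z],
$$
has a solution in $\Mcal$.
\end{theorem}

\section{Some results in Complex Analysis}

We begin with three classical facts (see \cite{Forster}, \S26).

\begin{theorem}\label{Open}
Let $Y$ be an open Riemann surface.
\begin{enumerate}
\item Every divisor on $Y$ is the divisor of a meromorphic function.
\item Every complex-valued function on a closed discrete subset of $Y$ extends to a holomorphic function on $Y$.
\item If $(U_j)$ is an open cover of $Y$ and $(\lambda_{jk})$ is an additive cocycle of holomorphic functions on the sets $U_j\cap U_k$, then there are holomorphic functions $\lambda_j$ on $U_j$ with $\lambda_{jk}=\lambda_j-\lambda_k$.
\end{enumerate}
\end{theorem}

A Stein manifold is the union of non-empty holomorphically convex compact sets $K_1,K_2,\ldots$, each contained in the interior of the next. We need the \emph{Oka-Weil Theorem} in the following form.

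\begin{lemma}\label{OkaWeil}
Let $X$ be a Stein manifold, $K\subset X$ a holomorphically convex compact set, $P\subset X$ a finite set, and $U$ an open set containing $K\cup P$. There is a compact neighbourhood $K'\subset U$ of $K\cup P$ such that every holomorphic function on $U$ is a uniform limit on $K'$ of elements of $\Acal(X)$.
\end{lemma}
\begin{proof}
Let $q\notin K\cup P$. Choose $a,b\in\Acal(X)$ with $a(q)=b(q)=1$, with $|a|<1$ on $K$ and with $b=0$ on $P$. For large $m$ we have $|a^mb|<1$ on $K\cup P$. Hence $K\cup P$ is holomorphically convex. It therefore has a holomorphically convex compact neighbourhood $K'\subset U$, to which the Oka-Weil Theorem applies (see \cite{Hormander}, Chapter V).
\end{proof}

For a complex manifold $X$, define
$$
\Bcal(X)=\{n\in\Mcal(X)\colon n^5+1\mbox{ is a square in }\Mcal(X)\}.
$$
This set contains $\C$. The next lemma is a form of the theorems of \emph{Montel} and \emph{Picard}.

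\begin{lemma}\label{Montel}
Every element of $\Bcal(X)$ is a holomorphic map $X\to\Pro^1(\C)$. The family $\Bcal(X)\cup\{\infty\}$ is equicontinuous for the spherical metric, and it is a compact metrizable space for locally uniform convergence. Moreover, $\Bcal(\C)=\C$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the compact Riemann surface of $w^2=v^5+1$. It has genus two, so its universal cover is the unit disc. A meromorphic solution of $w^2=n^5+1$ gives a map $\gamma$ to $\Gamma$ with $n=v\circ\gamma$, which is holomorphic outside an analytic subset of $X$ of codimension at least two. The complement of this subset in a coordinate ball is simply connected. There $\gamma$ lifts to the disc, and the lift extends to the ball by Riemann's extension theorem and the maximum principle. Hence $\gamma$ is holomorphic on $X$. Thus $\Bcal(X)\cup\{\infty\}$ is the set of maps $v\circ\gamma$ with $\gamma\colon X\to\Gamma$ holomorphic.

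By the Schwarz-Pick Lemma, these maps $\gamma$ are equicontinuous for the hyperbolic metric of $\Gamma$. By Ascoli's Theorem they form a compact set. If $X=\C$, they are constant by Liouville's Theorem.
\end{proof}

\section{Proof of Theorem \ref{Cubic} (Cubic Forms)}\label{SecCubic}

Suppose that $0$, $\ord_pg$ and $\ord_ph$ are pairwise incongruent modulo $3$ at some point $p$. If $x$ and $y$ are not both zero, then $x^3$ and $gy^3$ have different orders at $p$. So the order of $x^3+gy^3$ is congruent to $0$ or to $\ord_pg$, and $x^3+gy^3\ne h$. This proves that the condition is necessary.

For the rest of the proof we assume that there is no such point. We will obtain a solution from an equivariant map to the Fermat cubic.

Let $S\subset X$ be the closed discrete set of zeroes and poles of $g$ and $h$. Let $G=\mu_3\times\mu_3$, where $\mu_3$ is generated by $\omega=e^{2\pi i/3}$. The space
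$$
\{(p,\alpha,\beta)\in(X\setminus S)\times\C^2\colon \alpha^3=g(p),\ \beta^3=h(p)\}
$$
is an unramified covering of $X\setminus S$. The group $G$ acts simply transitively on its fibres by
$$
(\zeta,\eta)(p,\alpha,\beta)=(p,\zeta\alpha,\eta\beta).
$$
Filling in the punctures, we obtain a proper branched covering $\rho\colon Y\to X$ with an action of $G$ and with $Y/G=X$ (see \cite{Forster}, \S8). The functions $\alpha$ and $\beta$ are meromorphic on $Y$. The surface $Y$ may be disconnected, but each component maps onto $X$ and so is an open Riemann surface. The stabilizer of a point above $p$ is generated by
$$
\sigma_p=\left(\omega^{\ord_pg},\omega^{\ord_ph}\right).
$$

Let $E\subset\Pro^2(\C)$ be the curve $A^3+B^3=C^3$, on which $G$ acts by
$$
(\zeta,\eta)[A:B:C]=[A:\zeta B:\eta C].
$$
By our assumption, two of the numbers $1$, $\omega^{\ord_pg}$, $\omega^{\ord_ph}$ are equal. Hence $\sigma_p$ fixes a line of $\Pro^2(\C)$ pointwise. This line meets $E$, so
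\begin{equation}\label{fixed}
\sigma_p\mbox{ has a fixed point }e_p\in E,\quad\mbox{for each }p\in S.
\end{equation}

\begin{lemma}\label{graph}
The vertices of an infinite, connected, locally finite graph can be arranged in a sequence in which each vertex has a neighbour that comes later.
\end{lemma}
\begin{proof}
The complement of a finite set of vertices has finitely many components. Adding the finite components to the set, we get a finite set whose complement has only infinite components. Hence the graph is exhausted by finite sets $\emptyset=F_0\subset F_1\subset\cdots$ with this property.

For $v\in F_{k+1}\setminus F_k$, let $d(v)$ be the length of a shortest path which avoids $F_k$ and joins $v$ to a vertex outside $F_{k+1}$. Such a path exists by the choice of $F_k$. List the sets $F_{k+1}\setminus F_k$ one after the other, each in order of non-increasing $d$. The second vertex of a shortest path from $v$ then comes after $v$.
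\end{proof}

\begin{lemma}\label{continuous}
There is a continuous $G$-equivariant map $\varphi\colon Y\to E$.
\end{lemma}
\begin{proof}
Choose a locally finite family of pairwise disjoint closed coordinate discs $\Delta_p$ centred at the points $p\in S$. Each component of $\rho^{-1}(\Delta_p)$ contains exactly one point above $p$. Fix one such point $q$, and let $\varphi$ be the constant $\sigma e_p$ on the component containing $\sigma q$, for $\sigma\in G$. By \eqref{fixed} this is well defined, and it is equivariant.

Removing the interiors of the discs from $X$ leaves a connected non-compact surface with boundary. Triangulate it, and call two triangles neighbours if they share an edge. We get an infinite, connected, locally finite graph. List the triangles as $T_1,T_2,\ldots$ according to Lemma \ref{graph}. We extend $\varphi$ over them in this order.

The covering $\rho$ is trivial over $T_j$. After choosing a sheet, an equivariant map $\rho^{-1}(T_j)\to E$ is the same thing as a map $T_j\to E$. When we reach $T_j$, this map is already prescribed on some vertices and edges. It is not prescribed on the interior of an edge shared with a later triangle, so the prescribed part lies in the union of the other two edges. As $E$ is path connected, the map extends to this union. Composing with a retraction of $T_j$ onto the union, we extend it to $T_j$.

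The resulting map is continuous, because the discs and the triangles form a locally finite closed cover of $X$.
\end{proof}

\begin{lemma}\label{holomorphic}
There is a holomorphic $G$-equivariant map $\Phi\colon Y\to E$ which sends no component of $Y$ into the line $C=0$.
\end{lemma}
\begin{proof}
Identify $E$ with a torus $\C/\Lambda$, on which $\C$ acts by translations. Automorphisms of $E$ are affine, so there is a character $\chi\colon G\to\C^*$ such that
\begin{equation}\label{affine}
\sigma(e+\tau)=\sigma e+\chi(\sigma)\tau\qquad(\sigma\in G,\ e\in E,\ \tau\in\C).
\end{equation}
Take $\varphi$ from Lemma \ref{continuous}. Let $\Pcal$ be the set of continuous functions $\psi\colon Y\to\C$ such that the map $\varphi-\psi\colon Y\to E$ is holomorphic.

First we show that $\Pcal$ is not empty. Cover $Y$ by discs $U_j$, and lift $\varphi$ to continuous functions $\varphi_j\colon U_j\to\C$. The differences $\varphi_j-\varphi_k$ take values in $\Lambda$. Hence they are locally constant, and they form a holomorphic cocycle. By Theorem \ref{Open} (3), applied on each component of $Y$, we have $\varphi_j-\varphi_k=\lambda_j-\lambda_k$ with $\lambda_j$ holomorphic on $U_j$. The functions $\varphi_j-\lambda_j$ glue to an element of $\Pcal$.

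The difference of two elements of $\Pcal$ is continuous, and holomorphic modulo $\Lambda$, so it is holomorphic. Thus $\Pcal$ is an affine space over the space of holomorphic functions on $Y$. For $\psi\in\Pcal$ and $\sigma\in G$ put $\psi^\sigma=\chi(\sigma)^{-1}\,\psi\circ\sigma$. By \eqref{affine} and the equivariance of $\varphi$,
\begin{equation}\label{conjugate}
\varphi-\psi^\sigma=\sigma^{-1}\circ(\varphi-\psi)\circ\sigma.
\end{equation}
Therefore $\psi^\sigma\in\Pcal$.

Now fix $q\in Y$ with $\rho(q)\notin S$, and fix $\tau\in\C$ such that $\varphi(q)-\tau$ is not on the line $C=0$. The points $\sigma q$ are distinct. By Theorem \ref{Open} (2) we can choose $\psi\in\Pcal$ with $\psi(\sigma q)=\chi(\sigma)\tau$ for all $\sigma\in G$. The average
$$
\psi_0=\frac19\sum_{\sigma\in G}\psi^\sigma
$$
belongs to the affine space $\Pcal$, is fixed by $G$, and satisfies $\psi_0(q)=\tau$. By \eqref{conjugate}, the holomorphic map $\Phi=\varphi-\psi_0$ is equivariant. No point $\Phi(\sigma q)$ lies on the line $C=0$, and every component of $Y$ contains one of the points $\sigma q$.
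\end{proof}

By Lemma \ref{holomorphic}, the functions $a=(A/C)\circ\Phi$ and $b=(B/C)\circ\Phi$ are meromorphic on $Y$, and $a^3+b^3=1$. For $\sigma=(\zeta,\eta)$ we have
$$
a\circ\sigma=\eta^{-1}a,\qquad b\circ\sigma=\zeta\eta^{-1}b,\qquad
\alpha\circ\sigma=\zeta\alpha,\qquad\beta\circ\sigma=\eta\beta.
$$
Hence $x=\beta a$ and $y=\beta b/\alpha$ are invariant under $G$, that is, they belong to $\Mcal(X)$. They satisfy
$$
x^3+gy^3=h(a^3+b^3)=h,
$$
which completes the proof of Theorem \ref{Cubic}.

\medskip
We turn to Corollary \ref{Qcrit}.

\medskip
\begin{proof}
Put $h=1+s^3/u$. Then $Q[u,s]$ says that $x^3+uy^3=h$ has a solution. If $h=0$, then $x=y=0$ is a solution, and the condition on orders is empty because $u=-s^3$. So assume $h\ne0$ and apply Theorem \ref{Cubic} with $g=u$.

A point with $3\mid\ord_pu$ gives no obstruction. If $3\nmid\ord_pu$, then $\ord_p(s^3/u)\ne0$. When this order is positive we have $\ord_ph=0$, and there is no obstruction at $p$. When it is negative we have $\ord_ph\equiv-\ord_pu$ modulo $3$, so $0$, $\ord_pu$ and $\ord_ph$ are pairwise incongruent.
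\end{proof}

\section{Proof of Theorem \ref{Dioph} (The Integers)}\label{SecDioph}

We first record what remains of Corollary \ref{Qcrit} on an arbitrary complex manifold $X$. We say that $u\in\Mcal(X)$ has a \emph{simple zero} at $p$ if $u$ is holomorphic near $p$, $u(p)=0$ and $du(p)\ne0$.

\begin{lemma}\label{Qyes}
Let $t\in\Acal(X)$ be non-constant, let $F$ be an entire function on $\C$, and let $c$ be a zero of $F$. Then $Q[t-c,F\circ t]$ holds in $\Mcal(X)$.
\end{lemma}
\begin{proof}
By Corollary \ref{Qcrit}, $Q[z-c,F]$ holds in $\Mcal$. Composition with $t$ is a field embedding $\Mcal\to\Mcal(X)$, so it carries a solution to a solution.
\end{proof}

\begin{lemma}\label{Qno}
Let $u,s\in\Mcal(X)$. Suppose that $u$ has a simple zero at $p$, and that $s$ is holomorphic near $p$ with $s(p)\ne0$. Then $Q[u,s]$ fails in $\Mcal(X)$.
\end{lemma}
\begin{proof}
The germ of $u$ is a prime element of the factorial ring of holomorphic germs at $p$. Let $\nu$ be the corresponding valuation. We have $\nu(u+s^3)=0$. The terms $ux^3$ and $u^2y^3$, when non-zero, have valuations congruent to $1$ and to $2$ modulo $3$. Hence their sum cannot have valuation $0$.
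\end{proof}

The set $\Bcal(X)$ may contain many non-constant functions. The next lemma deals with all of them at once.

\begin{lemma}\label{wild}
Let $X$ be a Stein manifold. There exists $t\in\Acal(X)$ such that, for every $n\in\Bcal(X)\setminus\Z$, the function $t-n$ has a simple zero at some point $q$ with $t(q)\notin\Z$. For $X=\C$ one can take $t=z$.
\end{lemma}
\begin{proof}
The last assertion holds because $\Bcal(\C)=\C$.

In general, the constants in $\Z\cup\{\infty\}$ form a closed subset of the compact metrizable space of Lemma \ref{Montel}. Hence $\Bcal(X)\setminus\Z$ is a union of compact sets $L_1,L_2,\ldots$. Exhaust $X$ by holomorphically convex compact sets $K_k$ as before Lemma \ref{OkaWeil}, and let $\Omega_k$ be the interior of $K_{k+1}$ with $K_k$ removed. This open set is not empty, since $X$ is connected and not compact. For $N\ge1$ put
$$
V_N=\{a\in\C\colon |a|<N,\ \dist(a,\Z)>1/N\}.
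$$

We construct $t_1,t_2,\ldots\in\Acal(X)$ by induction, starting with $t_1=0$. Suppose that $t_k$ is given. Each $n\in L_k$ takes a value outside $\Z\cup\{\infty\}$ at some point $p\in\Omega_k$. Then $n(p)\in V_N$ for some $N$, and this is an open condition on $n$. By compactness, there are a finite set $P_k\subset\Omega_k$ and an integer $N_k$ such that
\begin{equation}\label{hit}
\mbox{for each }n\in L_k\mbox{ there is }p\in P_k\mbox{ with }n(p)\in V_{N_k}.
\end{equation}
Choose an open neighbourhood $U_0$ of $K_k$ and coordinate neighbourhoods $U_p\subset\Omega_k$ of the points $p\in P_k$, all pairwise disjoint. Let $U$ be their union, and let $K'$ be given by Lemma \ref{OkaWeil} for $K_k$, $P_k$ and $U$.

On $U_p$ take coordinates centred at $p$, and call the first one $\xi_p$. Let $\Delta_p$ be the one-dimensional disc on which $|\xi_p|\le\varepsilon$ and the other coordinates vanish. The closure of $V_{N_k}$ is a compact subset of $V_{2N_k}$. So, by equicontinuity, we can take $\varepsilon>0$ so small that $\Delta_p\subset K'$ and
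\begin{equation}\label{stay}
n(\Delta_p)\subset V_{2N_k}\quad\mbox{whenever }n\in\Bcal(X),\ p\in P_k\mbox{ and }n(p)\in V_{N_k}.
\end{equation}
Put $\ell_p=(2N_k+1)\xi_p/\varepsilon$. We approximate the function on $U$ which equals $t_k$ on $U_0$ and $\ell_p$ on $U_p$. This gives $t_{k+1}\in\Acal(X)$ with
$$
|t_{k+1}-t_k|<2^{-k-1}\mbox{ on }K_k,\qquad
|t_{k+1}-\ell_p|<2^{-k-1}\mbox{ on }\Delta_p\quad(p\in P_k).
$$

The sequence $(t_k)$ converges locally uniformly to some $t\in\Acal(X)$. For $p\in P_k$ we have $\Delta_p\subset K_{k+1}$, hence $|t-\ell_p|<1$ on $\Delta_p$.

Let $n\in L_k$, and take $p$ as in \eqref{hit}. By \eqref{stay}, $n$ is a holomorphic function near $\Delta_p$, and on the boundary circle of $\Delta_p$ we have
$$
|(t-n)-\ell_p|<1+2N_k=|\ell_p|.
$$
By Rouch\'e's Theorem, the restriction of $t-n$ to $\Delta_p$ has exactly one zero $q$, counted with multiplicity. Thus $t-n$ has a simple zero at $q$. Finally, $t(q)=n(q)$ lies in $V_{2N_k}$, so it is not an integer.
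\end{proof}

We can now prove Theorem \ref{Dioph} and Corollary \ref{H10}.

\medskip
\begin{proof}
Take $t$ from Lemma \ref{wild}. It is not constant, because $t-\frac12$ has a simple zero. If $n\in\Z$, then $n\in\Bcal(X)$, and $Q[t-n,\sin\pi t]$ holds by Lemma \ref{Qyes}. If $n\in\Bcal(X)\setminus\Z$, then $t-n$ has a simple zero at a point where $\sin\pi t$ does not vanish, and $Q[t-n,\sin\pi t]$ fails by Lemma \ref{Qno}. This proves the theorem.

Given a polynomial equation over $\Z$, adjoin for each unknown $n$ the two equations of $D[n,t,\sin\pi t]$. The resulting system has a solution in $\Mcal(X)$ exactly when the given equation has one in $\Z$. So the corollary follows from \cite{Matiyasevich}.
\end{proof}

\section{Proofs of results related to first-order theories}\label{SecFirst}

Let $X$ be a Stein manifold. We start with Theorem \ref{Def}.

\medskip
\begin{proof}
Consider the formula
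$$
I[n]:\quad\forall t\,\forall s\ \Big(\big(D[0,t,s]\wedge\forall m\,(D[m,t,s]\leftrightarrow D[m+1,t,s])\big)\rightarrow D[n,t,s]\Big).
$$
Every integer satisfies it, by induction. Conversely, the pair $(t,\sin\pi t)$ of Theorem \ref{Dioph} satisfies the premise, so $I[n]$ implies $n\in\Z$. Thus $I$ defines $\Z$.

Next we claim that $\Acal(X)$ is defined by
$$
H[f]:\quad\exists s\ \Big(s\ne0\wedge\forall n\,\big(I[n]\rightarrow(f=n\vee Q[f-n,s])\big)\Big).
$$
As in Iss'sa's argument, the point is that a holomorphic function can be composed with an entire function having infinitely many zeroes. If $f$ is constant, take $s=1$. If $f$ is holomorphic and not constant, take $s=\sin\pi f$ and use Lemma \ref{Qyes}.

Suppose now that $f$ is not holomorphic, and let $s\ne0$. The polar divisor of $f$ is not empty. Near a general point of it there are coordinates $\xi_1,\ldots,\xi_d$, centred at that point, in which $f=\xi_1^{-m}$ and $s=\xi_1^k\,v$. Here $m\ge1$, $k\in\Z$, and $v$ is holomorphic without zeroes. For a large integer $n$, the point $(n^{-1/m},0,\ldots,0)$ lies in this chart. There $f-n$ has a simple zero, while $s$ is holomorphic and non-zero. By Lemma \ref{Qno}, $Q[f-n,s]$ fails. Hence $H[f]$ fails, and the claim is proved.

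Finally, the subfield $\Q(i)$ is definable from $\Z$ without parameters. A non-constant meromorphic function takes some value in $\Q(i)$, by the open mapping theorem. Therefore $f$ is constant if and only if, for every $q\in\Q(i)$, either $f=q$ or $1/(f-q)\in\Acal(X)$. None of these definitions depends on $X$.
\end{proof}

When $X$ is an open Riemann surface, there is a shorter definition of $\Acal(X)$:
$$
f\in\Acal(X)\quad\mbox{if and only if}\quad\forall u\ \big(Q[u,u]\rightarrow Q[u,uf]\big).
$$
Indeed, the case $u=0$ is trivial. For $u\ne0$, Corollary \ref{Qcrit} shows that $Q[u,u]$ means $\ord_pu>0$ whenever $3\nmid\ord_pu$, and that $Q[u,uf]$ means $2\ord_pu+3\ord_pf>0$ at the same points. So the implication holds when $f$ is holomorphic. If $f$ has a pole at $p$, it fails for a function $u$ whose divisor is $p$.

\medskip
Next we prove Corollary \ref{Undec}.

\medskip
\begin{proof}
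Take $t$ from Lemma \ref{wild} and put $u=t-\frac12$. For each $n\in\Z$, the function $u-n$ has a simple zero. Given any $A\subseteq\Z$, let $F$ be an entire function on $\C$ whose set of zeroes is $A$. By Lemmas \ref{Qyes} and \ref{Qno},
$$
A=\{n\in\Z\colon Q[u-n,F\circ u]\}.
$$
Hence, as $(u,s)$ ranges over $\Mcal(X)^2$, the formula $I[n]\wedge Q[u-n,s]$ defines all the subsets of $\Z$. Quantifiers over sets of integers can therefore be replaced by quantifiers over such pairs. This gives Item (1).

The ring $\Acal(X)$ is defined in $\Mcal(X)$ by $H$. Since $X$ is Stein, $\Mcal(X)$ is the field of fractions of $\Acal(X)$, so it is interpreted in $\Acal(X)$. Both interpretations are independent of $X$, and Item (2) follows.
\end{proof}

\section{Proofs of results related to the complex plane}\label{SecPlane}

We first prove Theorem \ref{Plane}.

\medskip
\begin{proof}
(1) By Lemma \ref{Montel}, the formula $\exists w\,(w^2=c^5+1)$ defines $\C$ in $\Mcal$. For $c\in\C$, Corollary \ref{Qcrit} shows that $Q[z-c,f]$ holds exactly when $\ord_cf\ge1$. So the required formula is
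$$
V[f,c]:\quad\exists w\ (w^2=c^5+1)\ \wedge\ Q[z-c,f].
$$

(2) The function $f$ has a pole if and only if $\exists c\,\exists g\,(fg=1\wedge V[g,c])$. The negation of this formula is universal.

(3) The existential formula
$$
W[f,c]:\quad\exists g\ \big(fg=z-c\wedge V[g,c]\big)
$$
says that $c\in\C$ and $\ord_cf\le0$. Following the method of R. Robinson \cite{Robinson}, consider
$$
\exists f\,\exists a\ \Big(f\ne0\wedge an=1\wedge V[f,a]\wedge
\forall b\,\forall c\ \neg\big(V[f,b]\wedge c(1-b)=b\wedge W[f,c]\big)\Big).
$$
This is equivalent to an $\exists\forall$-formula in $n$. It says that $n\in\C^*$, and that some non-zero $f$ vanishes at $1/n$ and vanishes at $b/(1-b)$ whenever it vanishes at a point $b\ne1$.

If $n$ is a positive integer, then $f=\prod_{k=1}^n(kz-1)$ has these properties. For any other $n\in\C^*$, such an $f$ would vanish at $1/(n-k)$ for all $k\ge0$. This is impossible, since these points accumulate at $0$. Thus the formula defines the positive integers, and Item (3) follows from \cite{Matiyasevich}.

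(4) For constants $a$ and $c$, the formula $V[e^z-a,c]$ says that $e^c=a$. So the graph of the exponential on $\C$ is positive existential. We conclude by an argument of Laczkovich \cite{Laczkovich}. A constant $r$ is rational if and only if $r=a/b$ for constants $a$ and $b$ with $b$ invertible and $e^a=e^b=1$. A rational $r$ is an integer if and only if there is a constant $l$ with $e^l=2$ and $e^{rl}\in\Q$, because $|e^{rl}|=2^r$.
\end{proof}

Now we prove Theorem \ref{Proj}.

\medskip
\begin{proof}
We allow $z$ and $i$ as parameters. The sets $\Z$, $\Q$, $\C$, $\Acal$ are definable, and so is evaluation at points of $\C$, including the value $\infty$.

We claim that a number $c\in\C\setminus\Q$ is real if and only if there are $F,G\in\Acal$, with $G\ne0$, such that the values $F(k)$ for $k\in\Z$ are distinct rationals and
$$
G\left(\frac1{F(k)-c}\right)=0\quad\mbox{for all }k\in\Z.
$$
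Distinct zeroes of $G$ tend to infinity, so the condition implies that $F(k)\to c$ as $|k|\to\infty$. Conversely, if $c$ is real, then Theorem \ref{Open} provides $F$ and $G$. Hence $\R$ is definable in $\Mcal$.

Every projective subset of $\R^m$ is definable with parameters in $(\R,+,\cdot,\Z)$ (see \cite{Kechris}, 37.6), and therefore in $\Mcal$. Fix a Borel isomorphism $\theta\colon\R\to\Pro^1(\C)^\N$. The relation `the $k$-th term of $\theta(r)$ is $a$' is Borel, hence definable. Using evaluation, we see that the relation $\theta(r)=\kappa(f)$ is definable. It follows that every projective subset of $\Mcal^m$ is definable.

For the converse, note that $(g,h)\mapsto\kappa(g/h)$ is a Borel map on the Polish space of pairs of entire functions with $h\ne0$. So $\kappa(\Mcal)$ and the images of the graphs of $+$ and $\cdot$ are Borel images of Borel sets, and in particular they are projective. The projective sets contain the points and are closed under products, Boolean operations and projections. Hence every definable set is projective.
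\end{proof}

\section{Proof of Theorem \ref{Buchi}}\label{SecBuchi}

Vojta \cite{Vojta} proved that a non-constant holomorphic map from $\C$ to the surface of B\"uchi sequences of length eight has its image in a trivial line. In other words, the formula
$$
F[x,y]:\quad\bigwedge_{k=0}^{7}P_2(y+2kx+k^2)
$$
holds in $\Mcal$ exactly when $y=x^2$ or both $x$ and $y$ are constant. We apply B\"uchi's argument, in the form used in \cite{Pasten}. If $x$, $y$, $zx$ and $z^2y$ are all constant, then $x=y=0$. Therefore
\begin{equation}\label{square}
y=x^2\quad\mbox{if and only if}\quad F[x,y]\wedge F[zx,z^2y].
\end{equation}
Since $4xy=(x+y)^2-(x-y)^2$, multiplication is positive existential over $\Lcal_2^z$. The first assertion now follows from Corollary \ref{Undec}.

By Theorem \ref{Plane} (4) and \cite{Matiyasevich}, no algorithm decides the solvability in $\Mcal$ of systems of polynomial equations over $\Z[z,e^z]$. By adding unknowns, we can rewrite such a system as a list of linear equations over this ring and of relations $y=x^2$. By \eqref{square}, each of these relations can be replaced by sixteen equations, each saying that a linear expression equals the square of a new unknown. Every element of $\Mcal$ is a difference of two squares, so we may substitute such a difference for each unknown that occurs linearly. The result is a system of diagonal quadratic equations, computable from the given system and solvable exactly when it is. This completes the proof of Theorem \ref{Buchi}.

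\end{document}
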